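\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\fp}{\mathbf{F}_p}
\newcommand{\bz}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\SP}{\mathcal{SP}}
\newcommand{\mic}{\mathit{MIC}}
\newcommand{\hig}{\mathit{HIG}}
\newcommand{\ot}{\otimes}
\newcommand{\oH}{\overline{H}}
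\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}

\title{Spectral Liftings and the Cartier Transform\\
for All Nilpotent Connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the Ogus--Vologodsky correspondence extends beyond
nilpotence level $p-1$. We construct ring spectra $R_N$, for
$1\le N\le\infty$, with $R_1=\bz/p^2$, and prove that a smooth variety over
a perfect field has a Cartier transform of level $N$ if and only if its
structure sheaf lifts to $R_N$ by $\EE_2$-algebras. The comparison of de Rham
and Higgs complexes then holds with $N$ in place of $p-1$. In particular, a
lifting to $BP\langle n\rangle$ replaces $p$ by $p^{n+1}$ in both results,
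and a lifting to $MU$ removes all bounds on level and dimension.
\end{abstract}

\tableofcontents

\section*{Introduction}

On a smooth projective complex variety, Simpson's correspondence \cite{Si}
matches flat bundles with certain Higgs bundles, and identifies the de Rham
cohomology of the former with the Higgs cohomology of the latter. Ogus and
Vologodsky \cite{OV} found a counterpart in characteristic $p$. Let $X$ be a
smooth variety over a perfect field $k$, with relative Frobenius
$F\colon X\to X'$. Write $\mic_N(X)$ for the category of integrable
connections whose $p$-curvature is nilpotent of level at most $N$, and
$\hig_N(X')$ for the analogous category of Higgs modules. For $N=\infty$ we
mean all locally nilpotent objects. By \cite[2.8, 2.27]{OV}, a lifting of
$X'$ modulo $p^2$ gives, \emph{for $N=p-1$}, an equivalence
\begin{equation}\label{i1.e}
 \mic_N(X)\cong\hig_N(X'),
\end{equation}
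the Cartier transform, and, when $E$ has level $\ell\le N$ and corresponds to
$E'$, an isomorphism in the derived category
\begin{equation}\label{i2.e}
 \tau_{\le N-\ell}\,F_*(E\ot\Omega^\bullet_X)\cong
 \tau_{\le N-\ell}\,(E'\ot\Omega^\bullet_{X'}).
\end{equation}
This generalizes the decomposition theorem of Deligne and Illusie \cite{DI}.
One can take $N=\infty$ if the Frobenius morphism lifts as well
\cite[2.11, 2.28]{OV}. That condition rarely holds, and curves show that it
is not necessary. On the other hand, a lifting of $X$ to $W(k)$ is not
sufficient \cite[\S4.5]{OV}.

The purpose of this paper is to find, for every $N$, the lifting hypothesis
which is exactly right. We construct a tower of $\EE_\infty$-ring spectra
$R_N$, $1\le N\le\infty$, whose only nonzero homotopy groups are
\[
 \pi_0R_N=\bz/p^2,\qquad \pi_{2j}R_N=\fp\quad(0<j<N).
\]
A \emph{lifting of $X'$ to $R_N$} consists of $\EE_2$-algebras over $R_N$
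lifting the rings of functions on small affine open sets, with restriction
maps which are compatible up to homotopy (Definition~\ref{lift.d}). For $N=1$
this is a flat lifting modulo $p^2$. Our main result is that the following
three conditions are equivalent, in every dimension, for every prime $p$ and
every $1\le N\le\infty$.
\begin{enumerate}
\item $X'$ has a lifting to $R_N$.
\item The Azumaya algebra $F_*D_X$ splits on the $N$th infinitesimal
neighborhood of the zero section of the cotangent bundle of $X'$.
\item There is an equivalence (\ref{i1.e}) which is local on $X$, is
$\cO_{X'}$-linear, and matches the $p$-curvature with the negative of the
Higgs field.
\end{enumerate}
More precisely, the liftings form a gerbe which is equivalent to the gerbe of
splittings. For $N=1$, an equivalence of this kind is part of
\cite[Theorem~4.5]{OV}. Each lifting also gives the isomorphism (\ref{i2.e}).

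Ring maps into $R_N$ now yield sufficient conditions. There is a map
$\bz/p^2\to R_{p-1}$, because the first $p$-torsion in the stable homotopy
groups of spheres lies in degree $2p-3$. This accounts for the bound of
\cite{OV}. There are also maps
\[
 BP\langle n\rangle\to R_{p^{n+1}-1},\qquad MU\to R_\infty .
\]
So a lifting to the truncated Brown--Peterson spectrum $BP\langle n\rangle$
gives (\ref{i1.e}) and (\ref{i2.e}) with $N=p^{n+1}-1$. A lifting to $MU$
gives a correspondence for all nilpotent connections, and a comparison of the
untruncated complexes. One might hope that a lifting to characteristic zero
would do the same once $p$ is large. We show that this fails, already for
$N=p$, for every variety of dimension at least two with ample cotangent
bundle.

The Cartier transform has been extended to log schemes by Schepler \cite{Sc}
and to coefficients modulo $p^n$ by Xu \cite{Xu}. It has been recast in terms
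of the de Rham stack by Terentiuk \cite{Te} and Bhatt \cite{Bh}. In the
absence of a Frobenius lifting, the resulting correspondences require divided
powers on the Higgs field, or level less than $p$, or a twist by a gerbe.
Petrov \cite{Pe} showed that the de Rham complex of a liftable variety need
not decompose in degree $p$. The idea that liftings to ring spectra should
improve the bound $p$ comes from Mathew's proof of Kaledin's degeneration
theorem \cite{Ma} and from Devalapurkar \cite{De}, whose work is the closest
to ours in method. He proves Hodge--de Rham degeneration in dimension less
than $p^{n+1}$ when the derived category of a proper $X$ lifts to
$BP\langle n\rangle$ and the Hochschild--Kostant--Rosenberg spectral sequence
degenerates. Those results concern constant coefficients and give sufficient
conditions only. Our main external input is the computation of topological
Hochschild homology in characteristic $p$ by Bhatt, Morrow, and Scholze
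\cite{BMS}, which we use in the form of a Hopf algebroid, in the manner of
\cite{LW}.

Here is a plan of the paper. In section~\ref{lift.s} we define $R_N$ and show
in Proposition~\ref{mod.p} that a lifting of a ring $A$ is the same as a
certain module over $\THH(A)$. In section~\ref{split.s} we attach connections
to such modules, and prove in Proposition~\ref{split.p} that their duals are
splitting modules. Section~\ref{cart.s} contains the main results: the
equivalence of gerbes (Theorem~\ref{gerbe.t}), the Cartier transform and its
converse (Theorem~\ref{cart.t}), and the comparison of cohomology
(Theorem~\ref{dr.t}). Section~\ref{app.s} treats cobordism spectra and the
counterexample. It also shows that $\EE_2$ cannot be replaced by
$\EE_\infty$. A formal lemma is proved in an appendix.

We should say what is not done here. The base is a perfect field, whereas
\cite{OV} allows a general base. Our equivalences are not asserted to
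preserve tensor products. We show that every lifting can be made homotopy
coherent when $\dim X<2p$ (Proposition~\ref{coh.p}), but we do not know this
in higher dimension; the three main theorems do not depend on it.

Throughout, $X$ is smooth, separated, of finite type and of pure dimension
$d$ over $k$. We identify the open sets of $X$ and $X'$. Connections are
integrable, and they and Higgs modules are quasi-coherent. We use the
language of \cite{HA} for ring spectra. A spectrum is \emph{even} if its odd
homotopy groups vanish.

\section{Liftings to ring spectra}\label{lift.s}

\subsection{The rings $R_N$}

Let $K=\THH(\fp)$. By B\"okstedt's theorem, $\pi_*K=\fp[\sigma]$ with
$\sigma$ in degree two. Put $K_N=\tau_{\le 2N}K$ and $K_\infty=K$. If $A$ and
$C$ are $\EE_\infty$-rings, then $\Map(\THH(A),C)$ is the free loop space of
$\Map(A,C)$. Hence the map $K\to K_N$ defines a loop $\lambda$ in
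$\Map(\fp,K_N)$, based at the composite $\fp\to K\to K_N$. Using this
composite on both sides, form the $\EE_\infty$-ring
\[
 B_N:=\fp\times_{K_N}\fp .
\]
Since $\Map(\fp,\fp)$ is contractible, a map $\fp\to B_N$ is the same as a
based loop in $\Map(\fp,K_N)$. Let $s_0$ correspond to the constant loop and
$s_1$ to $\lambda$, and define
\begin{equation}\label{rn.e}
 R_N:=\fp\times_{s_0,\,B_N,\,s_1}\fp .
\end{equation}

\begin{lemma}\label{rn.l}
For $1\le N\le\infty$ we have $\pi_0R_N=\bz/p^2$ and $\pi_{2j}R_N=\fp$ for
$0<j<N$. The other homotopy groups vanish, and $R_N=\tau_{\le 2N-2}R_\infty$.
\end{lemma}

\begin{proof}
By the Mayer--Vietoris sequence, $B_N$ has homotopy $\fp$ in degree $0$ and
in the degrees $2j-1$, $1\le j\le N$, and no other homotopy. A second
application proves everything except the structure of the ring
$\pi_0R_N=R_1$, which has order $p^2$. If $p=0$ in this discrete ring, there
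is a map $\fp\to R_1$, so $s_0$ and $s_1$ are homotopic as maps to $B_1$.
Then $\lambda$ is trivial for $N=1$, and $K\to K_1$ factors through $\fp$.
This is absurd, since that map is nonzero on $\pi_2$.
\end{proof}

Call an affine open subset of $X$ \emph{small} if it admits an \'etale map to
$\mathbf A^d_k$.

\begin{definition}\label{lift.d}
Let $R$ be a connective $\EE_3$-ring with a map to $\fp$. A \emph{lifting} to
$R$ of a commutative $\fp$-algebra $A$ is a connective $\EE_2$-algebra
$\tilde A$ over $R$, with an equivalence $\fp\ot_R\tilde A\simeq A$ of
$\EE_2$-algebras over $\fp$. Liftings of a diagram of $\fp$-algebras are
defined in the same way.

A \emph{lifting of $X'$} to $R$ is a contravariant functor $\tilde\cO$ from
the small open sets to the \emph{homotopy category} of connective
$\EE_2$-algebras over $R$, with an isomorphism
$\fp\ot_R\tilde\cO\cong\cO_{X'}$. It is \emph{coherent} if it comes from a
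lifting of the diagram $U\mapsto\cO_{X'}(U)$.
\end{definition}

We write $\cL_N(X)$ for the groupoid of liftings of $X'$ to $R_N$. A lifting
of $A$ to $R_1$ is discrete and flat, so $\cL_1(X)$ is the usual groupoid of
liftings modulo $p^2$.

\subsection{Liftings as modules}

For a commutative $\fp$-algebra $A$, or a diagram of such, put
\[
 A_N:=A\ot_{\fp}K_N,\qquad H_N(A):=\THH(A)\ot_KK_N .
\]
Thus $H_N(A)$ is an $\EE_\infty$-algebra over $A_N$. Let $Y_N(A)$ be the
space of $H_N(A)$-modules $M$ equipped with an $A_N$-linear equivalence
$A_N\simeq M$. It is also the space of maps $H_N(A)\to A_N$ of
$\EE_1$-algebras over $A_N$ \cite[\S4.7.1]{HA}.

\begin{proposition}\label{mod.p}
Let $A$ be a diagram of commutative $\fp$-algebras. The space of liftings of
$A$ to $R_N$ is equivalent to $Y_N(A)$, compatibly with restriction of
diagrams and with change of $N$.
\end{proposition}

\begin{proof}
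The maps $s_0$ and $s_1$ are surjective on $\pi_0$. By Milnor patching
\cite[\S16.2]{SAG}, the symmetric monoidal category of connective
$R_N$-modules is the fiber product of the categories of connective modules
over the three rings in (\ref{rn.e}). A lifting of $A$ is therefore a
connective $\EE_2$-algebra $\bar A$ over $\fp$ with an equivalence
$s_1^*\bar A\simeq s_0^*A$. Base change along $B_N\to\fp$ identifies $\bar A$
with $A$. So the liftings are the $B_N$-algebra maps $s_1^*A\to s_0^*A$ which
induce the identity on $\pi_0$; any such map is an equivalence. By
adjunction, these are the maps $A\to s_{1*}s_0^*A$ of $\EE_2$-algebras over
$\fp$ which induce the identity on $\pi_0$.

As an $\EE_\infty$-ring, $s_0^*A=A\times_{A_N}A$. With its $\fp$-algebra
structure given by $s_1$, it is the fiber product of two maps of
$\EE_\infty$-algebras over $\fp$,
\[
 f,g\colon A\to A_N .
\]
Here $f$ is the obvious map. The map $g$ has the same underlying ring map,
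but its compatibility with the maps from $\fp$ is twisted by $\lambda$. The
space of endomorphisms of $A$ is discrete. Hence the space of liftings is the
space of homotopies from $f$ to $g$ as maps of $\EE_2$-algebras over $\fp$.

Let $\cC$ be the category of $\EE_1$-algebras over $A_N$. Its unit is $A_N$,
and the associative algebras in $\cC$ are the $\EE_2$-algebras over $A_N$
\cite[5.1.2.2]{HA}. The maps $f$ and $g$ define two augmentations of
$A\ot_{\fp}A_N$. By Lemma~\ref{bar.l}, the homotopies between them are the
maps in $\cC$
\[
 A_N\ot_{g,\,A\ot_{\fp}A_N,\,f}A_N\longrightarrow A_N .
\]
It remains to identify the source. It is a pushout of $\EE_\infty$-algebras
over $A_N$. A map from it to another such algebra $C$ is a homotopy between
$f$ and $g$ as $\EE_\infty$-maps $A\to C$ over $\fp$. This is a loop in
$\Map(A,C)$, based at the given map and lying over the image of $\lambda$ in
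$\Map(\fp,C)$. The algebra $\THH(A)\ot_KK_N$ has the same universal property.
\end{proof}

Applied to diagrams with one or two arrows, the proposition shows that a map
of liftings over a ring map $A\to C$ induces a $\THH(A)$-linear map of the
associated modules, compatibly with composition.

\begin{lemma}\label{etale.l}
Let $1\le N\le\infty$.
\begin{enumerate}
\item Let $\tilde A$ be a lifting of $A$ to $R_N$ and let $A\to C$ be
\'etale. There is a map $\tilde A\to\tilde C$ to a lifting of $C$ with the
following property. For any other lifting $\tilde C_1$ of $C$, the maps
$\tilde A\to\tilde C_1$ over $A\to C$ are the same as the equivalences of
liftings $\tilde C\simeq\tilde C_1$.
\item If $U$ is small, then $\cO_{X'}(U)$ has a lifting to $R_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $\pi_0\tilde A$ is a commutative square-zero thickening of $A$, and
a map between liftings which reduces to the identity is an equivalence. So
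(1) follows from the invariance of \'etale extensions of $\EE_2$-algebras
under passage to $\pi_0$ \cite[\S7.5.4]{HA}. Since $k$ is perfect,
$H_N(k)=k_N$, and $k$ has a lifting by Proposition~\ref{mod.p}. Its tensor
product with $\Sigma^\infty_+\mathbf N^d$ lifts a polynomial ring over $k$.
Now (2) follows from (1).
\end{proof}

\section{Connections and topological Hochschild homology}\label{split.s}

\subsection{Splittings of $D_X$}

Let $\cS=S^\bullet T_{X'}$, with augmentation ideal $\cJ$. Put
$\cS_N=\cS/\cJ^{N+1}$, and let $\cS_\infty$ be the completion. Through the
$p$-curvature $\psi$, the sheaf $\cD=F_*D_X$ is an Azumaya algebra of rank
$p^{2d}$ over $\cS$ (\cite{BMR}, \cite[2.1]{OV}). A connection or Higgs module
has level at most $N$ if it is killed by $\cJ^{N+1}$.

A \emph{splitting of order $N$} is a module $\cB$ over $\cD\ot_\cS\cS_N$,
locally free of rank $p^d$ over $\cS_N$, together with a horizontal
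isomorphism $\cB/\cJ\cB\cong\cO_X$. Let $\SP_N$ be the stack of these. Such a
$\cB$ is invertible over $F^*\cS_N$, and its sheaf of $\cD$-linear
endomorphisms is $\cS_N$. Two splittings differ by an invertible
$\cS_N$-module trivialized modulo $\cJ$. In particular they are isomorphic
over any affine open set.

It is often more convenient to use the duals. Let $V_n$ be the $\cO_X$-dual
of $\cB/\cJ^{n+1}\cB$, with the dual connection, and let $V$ be the union of
the $V_n$ for finite $n\le N$. Thus $V_0=\cO_X$, and $V_n$ is the part of $V$
killed by $\cJ^{n+1}$. On a small open set with coordinates $t_1,\dots,t_d$,
put $\psi_i=\nabla_{\partial/\partial t_i}^p$. A generator of $\cB$ lifting
$1$ identifies $V$ with a space of divided power polynomials:
\begin{equation}\label{pd.e}
 V=\bigoplus_{|b|\le N}\cO_X\,\omega^{[b]},\qquad
 \psi_i=\partial/\partial\omega_i .
\end{equation}

\subsection{The connections attached to a module}

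For the rest of section~\ref{split.s}, fix a small open set $U=\Spec A$, with
coordinates as above. Identify $A'=\cO_{X'}(U)$ with $A^p\subseteq A$. Let
$P$ be the perfection of $A$, which is faithfully flat over $A$ and $A'$. Put
\[
 Q=P\ot_{A'}P,\qquad H=\THH(A'),\qquad H_N=H_N(A'),\qquad \oH=H\ot_K\fp .
\]

Let $A\langle\xi_1,\dots,\xi_d\rangle$ be the divided power envelope of the
diagonal of $U$, where $\xi_i=1\ot t_i-t_i\ot1$. Let
$\cP=P\ot_AA\langle\xi\rangle\ot_AP$. By \cite[\S4]{BO} and faithfully flat
descent, $E\mapsto E\ot_AP$ is an equivalence from locally nilpotent
connections on $U$ to comodules over the Hopf algebroid $(P,\cP)$. The
coaction sends $e\in E$ to $\sum_a\nabla^a(e)\ot\xi^{[a]}$.

The ring $\cP$ is a free $Q$-module on the elements $\xi^{[pb]}$,
$b\in\mathbf N^d$. Those with $|b|\le j$ span the $j$th step $\Fil_j\cP$ of
its conjugate filtration. Let $\cR=\bigoplus_j\Fil_j\cP$ be the Rees ring,
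and let $\sigma\in\cR_1$ be the element $1\in\Fil_1\cP$. Then $\cR$ is free
over $Q[\sigma]$ on the elements $y_b:=\xi^{[pb]}\in\cR_{|b|}$.

\begin{proposition}[\cite{BMS}]\label{bms.p}
The spectra $\THH(P)$ and $\THH(Q)=\THH(P)\ot_H\THH(P)$ are even. The graded
Hopf algebroid $(\pi_{2*}\THH(P),\pi_{2*}\THH(Q))$ is isomorphic to
$(P[\sigma],\cR)$, naturally in $A$.
\end{proposition}

\begin{proof}
Let $C$ be a quasiregular semiperfect ring. By \cite[7.1, 7.2, 8.17]{BMS},
$\THH(C)$ is even and $\pi_{2*}\THH(C)$ is the graded ring of the Nygaard
filtration of $A_{\rm crys}(C)$. We normalize $\sigma$ so that it is the
class of $p$. By \cite[8.14]{BMS}, the divided Frobenius maps identify this
graded ring with the Rees ring of the conjugate filtration of
$A_{\rm crys}(C)/p$.

Apply this to the tensor powers of $P$ over $A'$. The inverse of the
Frobenius of $P$ carries them isomorphically onto the tensor powers of $P$
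over $A$. This cancels the Frobenius twist above, so the resulting
identifications are linear over each copy of $P$. Finally,
$A_{\rm crys}(C)/p$ is the divided power envelope of any surjection onto $C$
from a perfect ring. For $P\ot_kP\to P\ot_AP$ this envelope is $\cP$, by flat
base change, and similarly for more factors.
\end{proof}

For an $H$-module $M$, put
\[
 G_n(M):=\pi_{2n}(M\ot_H\THH(P)).
\]
Since $\cR$ is flat over $P[\sigma]$, the graded module $G=G(M)$ is a
comodule, with coaction $\rho\colon G\to G\ot_{P[\sigma]}\cR$. We claim that
each $G_n$ is a comodule over $(P,\cP)$. Define its coaction to be $\rho$
followed by
\[
 (G\ot_{P[\sigma]}\cR)_n\to G_n\ot_P\cP,\qquad
 x\ot r\mapsto\sigma^jx\ot r\quad(x\in G_{n-j},\ r\in\Fil_j\cP).
\]
The counit identity is clear. Since $\rho$ commutes with $\sigma$,
coassociativity follows from that of $\rho$ by applying the map
$x\ot r\ot r'\mapsto\sigma^{j+j'}x\ot r\ot r'$, where $j$ and $j'$ are the
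degrees of $r$ and $r'$. We thus obtain $A'$-linear functors $\Phi_n$ from
$H$-modules to connections on $U$, with
\[
 \Phi_n(M)\ot_AP=G_n(M),
\]
and horizontal maps $\sigma\colon\Phi_{n-1}(M)\to\Phi_n(M)$. They do not
depend on the coordinates, and they are natural in $U$.

To compute the $p$-curvature, reduce $\rho$ along the multiplication map
$Q\to P$. It becomes $x\mapsto\sum_b\theta_b(x)\ot y_b$, for certain
$P[\sigma]$-linear maps $\theta_b\colon G_n\to G_{n-|b|}$. The same reduction
turns $\sum_a\nabla^a(e)\ot\xi^{[a]}$ into $\sum_b\psi^b(e)\ot\xi^{[pb]}$.
Therefore
\begin{equation}\label{psi.e}
 \psi^b=\sigma^{|b|}\theta_b\quad\text{on }G_n(M).
\end{equation}

We first examine the $H$-module $A'=\pi_0H$.

\begin{lemma}\label{base.l}
The spectrum $A'\ot_{\oH}A'$ is even, and
$\cG_n:=\pi_{2n}(A'\ot_{\oH}A')$ is a finite projective $A'$-module.
Moreover:
\begin{enumerate}
\item The spectrum $A'\ot_H\THH(P)$ is even, $G_n(A')=\cG_n\ot_{A'}P$, and
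\[
 (\theta_b)_{|b|=n}\colon G_n(A')\to\prod_{|b|=n}G_0(A')
\]
is bijective.
\item The spectrum $\End_{\oH}(A')$ is even, with $\pi_{-2n}=\cG_n^\vee$, and
$\Phi_n$ induces a bijection
\[
 \pi_0\Hom_{\oH}(A',A'[2n])\to\Hom_\nabla(\Phi_n(A'),\Phi_0(A')).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\oH\ot_H\THH(P)=\THH(P)/\sigma=P$, and the map $\oH\to P$ factors
through $\pi_0\oH=A'$. Hence
\begin{align*}
 A'\ot_H\THH(P)&=A'\ot_{\oH}P=(A'\ot_{\oH}A')\ot_{A'}P,\\
 \THH(Q)/\sigma&=P\ot_{\oH}P=P\ot_{A'}(A'\ot_{\oH}A')\ot_{A'}P.
\end{align*}
The second spectrum is even, with homotopy $\cR/\sigma$. By faithful
flatness, $A'\ot_{\oH}A'$ is even, and $\cG_n\ot_{A'}Q$ is free over $Q$ on
the $y_b$ with $|b|=n$. So $\cG_n$ is finite projective.

The component of $\rho$ which maps $G(A')$ to
$G_0(A')\ot_P\cR/\sigma=\cR/\sigma$ is induced by the natural map
$A'\ot_{\oH}P\to P\ot_{\oH}P$. After reduction along $Q\to P$ it is the
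identity of $\cG_*\ot_{A'}P$. This proves (1).

By adjunction, $\End_{\oH}(A')=\Hom_{A'}(A'\ot_{\oH}A',A')$, which gives its
homotopy groups. The map $A'\to A'[2n]$ corresponding to $u\in\cG_n^\vee$
induces $u\ot1$ on $G_n(A')=\cG_n\ot_{A'}P$. Since $\sigma$ acts by zero on
$G(A')$, formula (\ref{psi.e}) shows that $\Phi_n(A')$ has vanishing
$p$-curvature. By Cartier descent, the base change to $P$ of the map in (2)
is the isomorphism $\cG_n^\vee\ot_{A'}P\to\Hom_P(G_n(A'),P)$. So that map is
bijective.
\end{proof}

\subsection{The splitting module of a lifting}

In this subsection $N$ is finite. If $M\in Y_N(A')$, then
$\pi_*M=A'[\sigma]/\sigma^{N+1}$ and $M\ot_{H_N}\oH=A'$. The Postnikov
filtration of $M$ has graded pieces $A'[2j]$, $0\le j\le N$.

\begin{proposition}\label{split.p}
For $M\in Y_N(A')$, the dual $\cB(M)$ of $\Phi_N(M)$ is a splitting of order
$N$ over $U$, and $V_n=\Phi_n(M)$ for $n\le N$.
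\end{proposition}

\begin{proof}
The Postnikov filtration and Lemma~\ref{base.l} show that $M\ot_H\THH(P)$ is
even. The fiber of $M/\sigma\to A'$ is $A'[2N+3]$. So the long exact sequence
for multiplication by $\sigma$ gives exact sequences
\[
 0\to\Phi_{n-1}(M)\xrightarrow{\ \sigma\ }\Phi_n(M)\to\Phi_n(A')\to0
 \qquad(n\le N).
\]
Thus the $V_n:=\Phi_n(M)$ form a horizontal filtration of $V:=\Phi_N(M)$,
with $V_{-1}=0$ and $V_0=(A,d)$. By (\ref{psi.e}), each $\psi_i$ maps $V_n$
into $V_{n-1}$. By (\ref{psi.e}) and Lemma~\ref{base.l}(1), the map
\[
 (\psi^b)_{|b|=n}\colon V_n/V_{n-1}\to\prod_{|b|=n}V_0
\]
is bijective. In particular $V$ is free over $A$, and there is an $A$-linear
retraction $r\colon V\to V_0$. The functionals $r\psi^b$, $|b|\le N$, form a
basis of $V^\vee$, by triangularity. Hence $V^\vee$ is free of rank one over
$F^*\cS_N$, and its reduction modulo $\cJ$ is $V_0^\vee=(A,d)$.
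\end{proof}

\begin{proposition}\label{local.p}
The space $Y_N(A')$ is nonempty and connected, and $M\mapsto\cB(M)$ is an
equivalence from its fundamental groupoid to $\SP_N(U)$. Its homotopy groups
of positive even degree vanish. For $i\ge0$, the group $\pi_{2i+1}$ has a
natural filtration with graded pieces $\cG_n^\vee\,\sigma^{n+i}$,
$1\le n\le N-i$.
\end{proposition}

\begin{proof}
The space is nonempty by Lemma~\ref{etale.l}. Let $M$ and $M'$ be two of its
points, with generators $m$ and $m'$. The space of paths between them is the
fiber over $m'$ of the evaluation at $m$,
\[
 e\colon\Hom_{H_N}(M,M')\to M',
\]
on underlying spaces. The Postnikov filtration of $M'$ induces a finite
filtration of the source, with graded pieces
\begin{equation}\label{gr.e}
 \Hom_{H_N}(M,A'[2j])=\End_{\oH}(A')[2j],\qquad 0\le j\le N.
\end{equation}
These are even by Lemma~\ref{base.l}. The corresponding graded piece of the
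fiber of $e$ has homotopy $\cG_n^\vee\sigma^j$ in degree $2j-2n$, for
$n\ge1$. So the fiber of $e$ is even, and $e$ is surjective on $\pi_0$. This
proves connectedness and the statements about homotopy groups. Since
$\pi_1M'=0$, it also shows that the homotopy classes of paths are the
elements of $\pi_0\Hom_{H_N}(M,M')$ which send the class of $m$ to that of
$m'$.

The groupoid $\SP_N(U)$ is connected too. It therefore suffices to show that
\[
 \Phi_N\colon\pi_0\End_{H_N}(M)\to\End_\nabla(V)=\cS_N(U)
\]
is bijective. Filter the target by the powers of $\cJ$. By (\ref{pd.e}) and
Cartier descent, $\cJ^j$ consists of the endomorphisms which kill $V_{j-1}$,
and $\cJ^j/\cJ^{j+1}=\Hom_\nabla(V_j/V_{j-1},V_0)$. Filter the source as in
(\ref{gr.e}), so that an element $u$ of its $j$th step factors through
$\tau_{\ge2j}M$. Let $\bar u\colon A'\to A'[2j]$ be the class of $u$ in the
$j$th graded piece. We have $\Phi_n(\tau_{\ge2j}M)=0$ for $n<j$. Also
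$\Phi_j(\tau_{\ge2j}M)=\Phi_0(A')$, and its map to $\Phi_j(M)$ is the
inclusion $\sigma^j\colon V_0\to V_j$. Hence $\Phi_N(u)$ kills $V_{j-1}$ and
induces the map $\Phi_j(\bar u)\colon V_j/V_{j-1}\to V_0$. By
Lemma~\ref{base.l}(2), $\Phi_N$ is bijective on graded pieces, and so it is
bijective.
\end{proof}

\section{The Cartier transform}\label{cart.s}

\subsection{The gerbes of liftings and of splittings}

\begin{theorem}\label{gerbe.t}
For every $1\le N\le\infty$ there is an equivalence of groupoids
\[
 \cL_N(X)\cong\SP_N(X),
\]
compatible with restriction to open sets and with change of $N$. In
particular, $X'$ lifts to $R_N$ if and only if $\cD$ splits over $\cS_N$.
\end{theorem}

\begin{proof}
Let $U$ be small and $A'=\cO_{X'}(U)$. For finite $N$,
Propositions~\ref{mod.p} and~\ref{local.p} identify the fundamental groupoid
of the space of liftings of $A'$ with $\SP_N(U)$. This is compatible with
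change of $N$, because $\Phi_n(M)$ depends only on $\tau_{\le2n}M$. The same
identification holds for $N=\infty$. Indeed, $Y_\infty(A')$ is nonempty and
is the limit of the spaces $Y_N(A')$. These have $\pi_2=0$, so homotopy
classes of paths in the limit are compatible systems of such classes.

Now let $U_1\subseteq U$ be small, and choose liftings $\tilde A$ and
$\tilde C$ over $U$ and $U_1$. A map $\tilde A\to\tilde C$ over the
restriction induces a horizontal map $V(\tilde A)|_{U_1}\to V(\tilde C)$
which is the identity on $V_0$. Its dual is a map of invertible
$F^*\cS_N$-modules which is the identity modulo $\cJ$, hence an isomorphism
of splittings. By Lemma~\ref{etale.l}(1) and the previous paragraph, this is
a bijection from homotopy classes of maps $\tilde A\to\tilde C$ over the
restriction to isomorphisms of splittings over $U_1$. It is compatible with
composition. Thus a lifting of $X'$ is the same as a family of splittings
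over the small open sets with a transitive system of gluing isomorphisms.
This is an object of $\SP_N(X)$.

For the last assertion, note that any splitting module becomes isomorphic to
$\cO_X$ modulo $\cJ$ after a twist by a line bundle on $X'$.
\end{proof}

Fix a lifting of $X'$ to $R_N$, with splitting module $\cB$ and dual $V$. For
$(E',\theta)\in\hig_N(X')$, let
\[
 \delta:=\psi\ot1+1\ot\theta\colon
 V\ot_{\cO_{X'}}E'\to V\ot_{\cO_{X'}}E'\ot\Omega^1_{X'} .
\]
As in \cite[2.23]{OV}, define $C^{-1}(E'):=\Ker\delta$, with the connection
induced by that of $V$.

By a \emph{Cartier transform of level $N$} we mean an $\cO_{X'}$-linear
equivalence between the stacks $\hig_N$ and $\mic_N$ on $X$ which carries
$\theta_\xi$ to $-\psi_\xi$, for every local vector field $\xi$ on $X'$.

\begin{theorem}\label{cart.t}
Let $1\le N\le\infty$.
\begin{enumerate}
\item For every lifting of $X'$ to $R_N$, the functor
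\[
 C^{-1}\colon\hig_N(X')\to\mic_N(X)
\]
is a Cartier transform of level $N$.
\item Conversely, if $X$ has a Cartier transform of level $N$, then $X'$ has
a lifting to $R_N$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose first that $N$ is finite. Under the identification
$V\ot E'=\mathcal{H}om_{\cO_X}(\cB,F^*E')$, the kernel of $\delta$ consists
of the $F^*\cS_N$-linear maps. So $C^{-1}(E')=\cB^{-1}\ot_{\cS_N}E'$, where
$\cB^{-1}$ is the inverse of the invertible $F^*\cS_N$-module $\cB$, with its
induced connection. A vector field $\xi$ acts on $\cB^{-1}$ through the
$p$-curvature as multiplication by $-\xi$. After the sign change
$\xi\mapsto-\xi$, the module $\cB^{-1}$ is therefore a splitting module, and
(1) is Morita equivalence.

Locally $X'$ lifts. So any Cartier transform differs locally from one of the
form (1) by an $\cS_N$-linear autoequivalence of the category of
$\cS_N$-modules, that is, by an invertible module. It follows that the image
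of $\cS_N$ is a splitting module. Now (2) follows from
Theorem~\ref{gerbe.t}.

For $N=\infty$, statement (1) follows because every object is the union of
its subobjects of finite level. In (2), the images of the $\cS_n$ form a
compatible system of splitting modules, and we take their limit.
\end{proof}

\subsection{Comparison of de Rham and Higgs complexes}

We use a double complex modeled on the one in \cite[\S2.5]{OV}.

\begin{theorem}\label{dr.t}
Fix a lifting of $X'$ to $R_N$. Let $E'\in\hig_N(X')$ and $E=C^{-1}(E')$.
There are natural isomorphisms in the derived category of $\cO_{X'}$-modules
as follows.
\begin{enumerate}
\item If $N=\infty$, then
$F_*(E\ot\Omega^\bullet_X)\cong E'\ot\Omega^\bullet_{X'}$.
\item If $N$ is finite and $E'$ has level at most $\ell\le N$, then
\[
 \tau_{\le N-\ell}\,F_*(E\ot\Omega^\bullet_X)\cong
 \tau_{\le N-\ell}\,(E'\ot\Omega^\bullet_{X'}).
\]
\end{enumerate}
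\end{theorem}

\begin{proof}
Let $E'_a\subseteq E'$ be the part killed by $\cJ^{a+1}$, with $E'_a=0$ for
$a<0$. For $n\le N$ let $W_n=\sum_aV_{n-a}\ot E'_a$. An index $\infty$ means
the whole module. The map $\delta$ is horizontal and sends $W_n$ into
$W_{n-1}\ot\Omega^1_{X'}$. So $\delta$ and $\nabla$ make
\[
 F_*(W_{N-i}\ot\Omega^j_X)\ot\Omega^i_{X'}
\]
a double complex. Let $L_N$ be its total complex.

We claim that $(W_{N-\bullet}\ot\Omega^\bullet_{X'},\delta)$ is a resolution
of $E$. This is local, so we may use (\ref{pd.e}). The operator
$u=\sum_b(-1)^{|b|}\omega^{[b]}\theta^b$ on divided power polynomials with
coefficients in $F^*E'$ is invertible, preserves each $W_n$ as does its
inverse, and satisfies $\delta u=u(\psi\ot1)$. Thus
$E=u(F^*E')\subseteq W_N$, and we may replace $\delta$ by $\psi\ot1$. The
complex then becomes the direct sum over $m\ge0$ of the tensor products of
$F^*E'_{N-m}$ with the part of weight $m$ of the divided power de Rham
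complex in $\omega_1,\dots,\omega_d$. That part is contractible for $m>0$,
and the claim follows.

We obtain maps
\[
 F_*(E\ot\Omega^\bullet_X)\xrightarrow{\ \alpha\ }L_N
 \xleftarrow{\ \beta\ }E'_{N-\bullet}\ot\Omega^\bullet_{X'},
\]
where $\alpha$ is a quasi-isomorphism and $\beta(e)=1\ot e$.

Suppose $N=\infty$. To show that $\beta$ is a quasi-isomorphism, it suffices
to show that $\cO_{X'}\to F_*(V\ot\Omega^\bullet_X)$ is one, since both sides
are bounded complexes of flat modules. The horizontal sections of $V$ lie in
$V_0$, so this is true in degree zero. Over a small open set, the cohomology
in degree $j$ is $\Ext^j_\cD(\cO_X,V)$. Write $V=\cB\ot_{\cS_\infty}V'$. By
flatness of completion and Morita equivalence, this group is
$\Ext^j_\cS(\cO_{X'},V')$, the Koszul cohomology of $V'$. As an $\cS$-module,
$V$ is a sum of $p^d$ copies of $V'$. By (\ref{pd.e}) it has no higher Koszul
cohomology. This proves (1).

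Suppose $N$ is finite. The source of $\beta$ agrees with
$E'\ot\Omega^\bullet_{X'}$ in degrees at most $N-\ell$. So it suffices to show
that $\beta$ is bijective on cohomology sheaves in those degrees. This is
local, so we may assume that $\cB$ extends to a splitting of infinite order.
Then $L_N\to L_\infty$ is a quasi-isomorphism, because both complexes compute
the de Rham complex of $E$. By (1), $\beta$ is identified with the inclusion
of $E'_{N-\bullet}\ot\Omega^\bullet_{X'}$ in $E'\ot\Omega^\bullet_{X'}$. This
proves (2).
\end{proof}

\subsection{Coherent liftings}

\begin{proposition}\label{coh.p}
If $d<2p$, then every lifting of $X'$ to $R_N$ is coherent, for all
$1\le N\le\infty$.
\end{proposition}

\begin{proof}
Since $\THH$ commutes with localization, the spaces $Y_N(\cO_{X'}(U))$ define
a sheaf of spaces $Y_N$ on $X$. By Proposition~\ref{mod.p} and
Theorem~\ref{gerbe.t}, we must lift a given section of $\SP_N$ to $Y_N$.

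We use the Adams operations of \cite[\S9.4]{BMS}. For an $\fp$-algebra $C$,
the group $\bz_p^\times$ acts naturally on the $C$-algebra $\THH(C)$. If $C$
is quasiregular semiperfect, it acts on $\pi_{2j}$ by $\chi^j$, where $\chi$
is the tautological character. Let $\Delta\subseteq\bz_p^\times$ be the
subgroup of order $p-1$. It acts on $Y_N$, on $\sigma$ by $\chi$, and on
$\cG_n$ by $\chi^n$. Put $Z_N=Y_N^{h\Delta}$.

Let $N$ be finite and $U$ small. By Proposition~\ref{local.p}, $Y_N(U)$ is
connected and has finitely many nonzero homotopy groups, all abelian and
killed by a power of $p$. Hence $Z_N(U)$ is nonempty and connected, and its
homotopy groups are the $\Delta$-invariants of those of $Y_N(U)$. The group
$\Delta$ acts on $\cG_n^\vee\sigma^{n+i}$ by $\chi^i$. So $Z_N(U)$ has the
same fundamental groupoid as $Y_N(U)$, and $\pi_jZ_N(U)=0$ for $1<j<2p-1$.
The map $Z_N(U)\to Z_{N-1}(U)$ is surjective on homotopy groups; here $Z_0$
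and $\SP_0$ are points. Consequently the fibers of
\[
 Z_N\to Z_{N-1}\times_{\SP_{N-1}}\SP_N
\]
have finitely many nonzero homotopy sheaves $\pi_j$, all with $j\ge2p-1$. The
obstructions to lifting a global section lie in the Zariski cohomology groups
$H^{j+1}(X,\pi_j)$, which vanish because $j+1>d$. By induction we obtain the
required sections for finite $N$, and a compatible system of them for
$N=\infty$.
\end{proof}

\section{Applications and examples}\label{app.s}

\subsection{Liftings to cobordism spectra}

Basterra and Mandell \cite{BM} show that $BP$ is a retract of $MU_{(p)}$ as
an $\EE_4$-ring. Hahn and Wilson \cite[Theorem~A]{HW} construct a form of
$BP\langle n\rangle$ which is an $\EE_3$-algebra over $BP$. We fix such a
form.

\begin{proposition}\label{maps.p}
There are maps of $\EE_3$-rings
\[
 \bz/p^2\to R_{p-1},\qquad BP\langle n\rangle\to R_{p^{n+1}-1},\qquad
 BP\to R_\infty,\qquad MU\to R_\infty .
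\]
\end{proposition}

\begin{proof}
The first is clear if $p=2$. For $p$ odd, let $Z$ be the free $p$-local
$\EE_\infty$-ring with a nullhomotopy of $p^2$. It is built from the Moore
spectrum $\mathbb S/p^2$ by attaching the extended powers
$((S^1)^{\wedge m})_{h\Sigma_m}$, $m\ge2$. Their first mod $p$ homology class
is the Dyer--Lashof class $\beta Q^1$, in degree $2p-2$. Also
$\pi_i\mathbb S_{(p)}=0$ for $0<i<2p-3$. Hence $\tau_{\le2p-4}Z=\bz/p^2$. By
Lemma~\ref{rn.l} there is a map $Z\to R_{p-1}$, and it factors through this
truncation.

For $MU$ we use a standard argument; compare \cite{CM}. By the universal
property of Thom spectra \cite{AB}, an $\EE_4$-map $MU\to R_\infty$ exists if
the fourfold delooping
\[
 BU\langle6\rangle=B^4BU\to B^5GL_1(R_\infty)
\]
of the $J$-homomorphism is nullhomotopic. The source has only even cells,
since its integral homology is free and even \cite[\S4]{AHS}. The target has
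only odd homotopy groups. So the map is nullhomotopic.

As $R_\infty$ is $p$-local, we get maps $BP\to MU_{(p)}\to R_\infty$.
Finally, let $N=p^{n+1}-1$. Then $BP\to BP\langle n\rangle$ is an equivalence
on $\tau_{\le2N-2}$, and we take the composite
\[
 BP\langle n\rangle\to\tau_{\le2N-2}BP\to\tau_{\le2N-2}R_\infty=R_N .
 \qedhere
\]
\end{proof}

Base change along a map of $\EE_3$-rings preserves $\EE_2$-algebras, and
hence liftings.

\begin{corollary}\label{chrom.c}
A Cartier transform of level $N$ exists, and satisfies the conclusion of
Theorem~\ref{dr.t}, in each of the following cases.
\begin{enumerate}
\item $X'$ lifts modulo $p^2$, and $N=p-1$.
\item $X'$ lifts to $BP\langle n\rangle$, and $N=p^{n+1}-1$.
\item $X'$ lifts to $BP$, to $MU$, or to the sphere spectrum, and
$N=\infty$.\qed
\end{enumerate}
\end{corollary}

Case (1) is the result of \cite{OV}. Theorem~\ref{gerbe.t} can also be read
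in the other direction. The obstruction to extending a splitting of order
$N-1$ lies in $H^2(X',S^NT_{X'})$, so every curve lifts to $R_\infty$. By
\cite[4.14]{OV}, so does every abelian variety.

\subsection{Commutative liftings}

For $N=1$, every $\EE_2$-lifting is commutative. From level $p$ on, the
difference matters.

\begin{lemma}\label{frob.l}
Let $V_1$ be the dual of a splitting of order one, and let $F_X$ be the
absolute Frobenius. Suppose that $\cO_X\to F_X^*V_1$ has a retraction which
is horizontal for the Frobenius descent connection. Then $F\colon X\to X'$
lifts modulo $p^2$. This is impossible if $X$ is projective of positive
dimension and $\Omega^d_X$ is ample.
\end{lemma}

\begin{proof}
By \cite[4.5]{OV}, $V_1$ is the sheaf of affine functions on the torsor of
Frobenius liftings attached to some lifting of $X'$ modulo $p^2$. By Cartier
descent, $\cO_X\to V_1$ has an $\cO_X$-linear retraction, which is a section
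of this torsor. Since $k$ is perfect, $X$ lifts too, and the section is a
lifting of $F$. Such a lifting splits the Cartier operator in degree $d$. It
therefore gives a nonzero map $F^*\Omega^d_{X'}\to\Omega^d_X$, that is, a
nonzero section of $(\Omega^d_X)^{\ot(1-p)}$.
\end{proof}

\begin{proposition}\label{einf.p}
If $X'$ has a lifting to $R_p$ by $\EE_\infty$-algebras and homotopy classes
of $\EE_\infty$-maps, then $F$ lifts modulo $p^2$.
\end{proposition}

\begin{proof}
In the proof of Proposition~\ref{mod.p}, the homotopy from $f$ to $g$ is now
one of $\EE_\infty$-maps. So $M$ is naturally an $\EE_\infty$-algebra over
$H$, and $G(M)$ is a commutative comodule algebra. We obtain horizontal
products $V_a\ot V_b\to V_{a+b}$ for $a+b\le p$, which are commutative and
associative. The $p$th power defines a horizontal map $F_X^*V_1\to V_p$ which
is the identity on $\cO_X$. Its image is killed by the $p$-curvature, so it
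lies in $V_0=\cO_X$. Now apply Lemma~\ref{frob.l}.
\end{proof}

Thus a projective curve of genus at least two lifts to $R_\infty$, but has no
commutative lifting to $R_p$. Theorem~\ref{cart.t}(2) would be false with
$\EE_\infty$ in place of $\EE_2$.

\subsection{A counterexample: large primes do not suffice}

\begin{proposition}\label{ample.p}
If $X$ has a splitting of order $p$ and $H^1(X',\Gamma^pT_{X'})=0$, then $F$
lifts modulo $p^2$.
\end{proposition}

\begin{proof}
Let $\cB$ be the splitting, and write $T=T_{X'}$. By \cite[4.5]{OV}, there is
a lifting of $X'$ modulo $p^2$ whose splitting module over the divided power
algebra \cite[2.8]{OV} agrees with $\cB$ to first order. Let $\cB^\gamma$ be
the reduction of that module to $\Gamma:=\bigoplus_{n\le p}\Gamma^nT$. Then
$\cB^\gamma$ and $\cB\ot_{\cS_p}\Gamma$ differ by a torsor under
$1+\Gamma^{\ge2}$. Since $(\Gamma^{\ge2})^p=0$, the truncated logarithm
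identifies this group with $\bigoplus_{n=2}^p\Gamma^nT$.

The ring $\overline\Gamma:=\Gamma/T\Gamma$ is concentrated in degrees $0$ and
$p$. So the map $1+\Gamma^{\ge2}\to\overline\Gamma^\times$ factors through the
summand $\Gamma^pT$, and by hypothesis the torsor becomes trivial over
$\overline\Gamma$. Hence
\[
 \cB^\gamma\ot_\Gamma\overline\Gamma\cong\cB\ot_{\cS_p}\overline\Gamma
 =F^*\overline\Gamma,
\]
compatibly with the projections to $\cO_X$. The projection on the right has a
horizontal section.

Now dualize. The dual of $\cB^\gamma$ is the sheaf of functions of degree at
most $p$ on the torsor of Frobenius liftings, and its $p$-curvature is
differentiation along the fibers \cite[1.5]{OV}. The dual of
$\cB^\gamma\ot_\Gamma\overline\Gamma$ is the kernel of this $p$-curvature. It
is spanned by the $p$th powers of affine functions, so it is $F_X^*V_1$ with
its Frobenius descent connection. Lemma~\ref{frob.l} applies.
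\end{proof}

\begin{corollary}\label{ample.c}
Let $S$ be smooth and of finite type over $\bz$. Let $\mathcal X/S$ be smooth
and projective of relative dimension $d\ge2$, with relatively ample cotangent
bundle. For all sufficiently large $p$, no geometric fiber $X$ of
characteristic $p$ has a Cartier transform of level $p$. In particular, $X$
lifts to $W(k)$, but $X'$ has no lifting to $BP\langle1\rangle$ or to $MU$.
\end{corollary}

\begin{proof}
By relative Serre vanishing and base change, there is an $n_0$ such that
$H^i(X,S^n\Omega^1_X\ot\Omega^d_X)=0$ for all $i>0$, all $n\ge n_0$, and all
fibers $X$. Since $d-1>0$, Serre duality gives $H^1(X,\Gamma^pT_X)=0$ for
$p\ge n_0$. The same holds on $X'$. The canonical bundle is ample, so $F$
does not lift. Now apply Proposition~\ref{ample.p}, Theorems~\ref{gerbe.t}
and~\ref{cart.t}, and Corollary~\ref{chrom.c}.
\end{proof}

\section{Appendix: homotopies between augmentations}

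\begin{lemma}\label{bar.l}
Let $\cC$ be a symmetric monoidal $\infty$-category with geometric
realizations. Let $E$ be an associative algebra in $\cC$, and let
$f,g\colon E\to\one$ be algebra maps to the unit. Let $\one\ot_{g,E,f}\one$
be the realization of the two-sided bar construction $\mathrm{Bar}_\bullet$.
Then the space of homotopies from $f$ to $g$, as algebra maps, is naturally
equivalent to the space of retractions of $\one\to\one\ot_{g,E,f}\one$.
\end{lemma}

\begin{proof}
A homotopy defines the retraction
$\one\ot_{g,E,f}\one\simeq\one\ot_{g,E,g}\one\to\one$. The space of
retractions is the fiber over the identity of
\[
 \mathrm{Tot}\,\Map(\mathrm{Bar}_\bullet,\one)\to\Map(\one,\one).
\]
So neither space changes under a fully faithful symmetric monoidal functor.
Using the Yoneda embedding and Day convolution \cite[\S4.8.1]{HA}, in a larger
universe, we may assume that $\cC$ is presentable and that its tensor product
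preserves colimits in each variable.

The algebra $\one$ is the endomorphism algebra of the object $\one$. Thus
algebra maps $E\to\one$ are left $E$-module structures on $\one$
\cite[\S4.7.1]{HA}. The homotopies from $f$ to $g$ form the fiber over the
identity of $\Map_E({}_f\one,{}_g\one)\to\Map(\one,\one)$. The left module
${}_g\one$ is the dual of the right module $\one_g$. By adjunction,
$\Map_E({}_f\one,{}_g\one)=\Map(\one\ot_{g,E,f}\one,\one)$, and the lemma
follows.
\end{proof}

\end{document}
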